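\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Word equations with forbidden factors]{Word equations with forbidden factors and first-order properties of repetitive words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solvability of word equations with regular constraints is decidable. It has been open whether this remains true if one may also demand that an unknown word is not a factor of another unknown word. We prove that it does. More generally, we decide whether a Boolean combination of conditions $T\in L_0P_1L_1\cdots P_\ell L_\ell$ has no, finitely many, or infinitely many solutions. Here the $L_i$ are regular languages, and $T$ and the $P_i$ are words in letters and unknowns, possibly twisted by a finite group.

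In the first part we show that a solvable system has a solution with a string attractor of computably bounded size. In the second part we show that the words of bounded attractor size which satisfy a given first-order sentence about positions and equal factors form an effective EDT0L language.

The result extends that of Havlena, He\v{c}ko, Hol\'ik and Leng\'al (MFCS 2025) from chain-free equations to arbitrary ones. If unknowns are allowed under a Kleene star, the problem becomes undecidable.
\end{abstract}

\maketitle

\section*{Introduction}

An instance of the decision problem \textsc{NotContains} consists of a finite system of word equations, a regular language for each unknown, and finitely many pairs $(P,T)$ of words in letters and unknowns. We ask for a solution $\sigma$ of the equations which respects the regular constraints and for which $\sigma(P)$ is not a factor of $\sigma(T)$, for each of the pairs.

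Without the pairs the problem is classical. Makanin \cite{Mak} decided solvability of word equations, and Schulz \cite{Sch} added regular constraints. Plandowski and Rytter \cite{PR} found that minimal solutions are highly compressible. This led to Plandowski's polynomial space algorithm \cite{Pla} and to the recompression method of Je\.z \cite{Jez}. Ciobanu, Diekert and Elder \cite{CDE} turned recompression into a finite automaton over endomorphisms which generates all solutions. Diekert and Elder \cite{DE} constructed such an automaton for equations twisted by a finite group, whose solvability had been decided in \cite{DG}.

Several natural extensions are undecidable. One quantifier alternation suffices, by Durnev \cite{Dur}, and Gambhir \cite{Gam} has recently shown that length equalities suffice, too. The absence of a factor is a very restricted universal statement. It cannot be expressed by word equations, because it defines the primitive words, and these are not expressible \cite{KMP}. It is also a basic predicate of string solvers, where it is needed to speak about the first occurrence of one string in another. It was studied in \cite{Abd,CHH} for unknowns which range over flat languages. Havlena, He\v{c}ko, Hol\'ik and Leng\'al \cite{HHHL} decided one such predicate under arbitrary regular constraints, and deduced decidability in combination with chain-free equations. To our knowledge, the problem for unrestricted word equations has remained open.

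We show that \textsc{NotContains} is decidable. Our main result, Theorem~\ref{thm:main}, allows several forbidden occurrences with regular conditions on the gaps between them. It covers twisted equations, and it decides finiteness of the solution set as well.

Let us explain why the existing algorithms do not apply. Recompression keeps its alphabet small by renaming letters which are no longer visible in the equation. Renaming preserves equalities, but it can create a forbidden occurrence. Moreover, as soon as a pattern has been compressed to a constant, avoiding it is a regular constraint, but the size of that constraint has no bound in terms of the input.

We separate the two difficulties, using the two devices which Diekert and Elder introduced to cope with twisting. The first is to work with equivalence classes of positions, of which only boundedly many are ``red''. We use the red positions to cut a solution into pieces, and we exchange the pieces for words of a simple shape without creating a forbidden occurrence. The result has a small string attractor in the sense of Kempa and Prezza \cite{KP}. The second device is to compress factors with a short period separately, because a twisted overlap with a small offset forces such a period. This gives a compression which commutes with the twisting. On words with a small attractor it never needs many letters, so no two letters have to be identified.

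We can then carry an arbitrary first-order sentence through the compression, and not only an equation (Theorem~\ref{thm:fo}). The logic in question is essentially the logic FC of Freydenberger and Peterfreund \cite{FP}, whose satisfiability problem is undecidable on arbitrary words. Related decision procedures are known for automatic sequences \cite{Sha} and for Sturmian words \cite{HMO}.

Some further ideas are borrowed. Lemma~\ref{lem:pieces} is a twisted form of an argument in \cite{PR}. The distinction between flat and non-flat languages, and the use of long powers to force an alignment, appear in \cite{HHHL}. Choosing local minima among non-periodic windows is the rule behind the synchronizing sets of Kempa and Kociumaka \cite{KK}. The separation of two sorts in Lemma~\ref{lem:translate} is that of Feferman and Vaught \cite{FV}.

\section{Organization of the paper}

\subsection{The overall structure}
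The results are stated in Section~\ref{sec:results}. The proof has two independent parts. Sections~\ref{sec:prep}--\ref{sec:small} produce solutions with small attractors. Sections~\ref{sec:compress} and~\ref{sec:automaton} prove the theorem on first-order sentences. Section~\ref{sec:together} joins the parts, and Section~\ref{sec:cons} gives consequences and an undecidable extension.

\subsection{Technical details}
No algorithm for word equations is used as a black box. The external facts needed for the two theorems are collected in Section~\ref{sec:prel}. A reader who is interested only in ordinary equations may take the group $G$ to be trivial. All bounds are computable, but they are very large and we make no claim about complexity.

\section{Preliminaries}\label{sec:prel}

\subsection{Words and periods}
The empty word is denoted by $1$. The \emph{positions} of a word $w$ are the numbers $0,\ldots,|w|$. They lie between the letters, and $w[i,j)$ is the factor between $i$ and $j$. The interval from $i$ to $j$ is an \emph{occurrence} of that factor. Two occurrences \emph{meet} if they share a letter. The words $xy$ and $yx$ are \emph{conjugate}.

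A number $d\geq1$ is a \emph{period} of $w$ if any two letters of $w$ at distance $d$ are equal. In particular, words of length at most $d$ have period $d$. By the theorem of Fine and Wilf \cite{FW}, a word with periods $p,q$ and of length at least $p+q-\gcd(p,q)$ has period $\gcd(p,q)$.

\begin{lemma}\label{lem:windows}
If $|w|\geq 2Q$ and every factor of $w$ of length $2Q$ has a period at most $Q$, then $w$ has a period at most $Q$.
\end{lemma}

\begin{proof}
Let a prefix of length at least $2Q$ have period $p\leq Q$, and let $a$ be the next letter. The factor of length $2Q$ which ends in $a$ has a period $q\leq Q$. The $2Q-1$ letters before $a$ therefore have period $\gcd(p,q)$. So the letters at distances $p$ and $q$ before $a$ agree, and the period $p$ extends to $a$.
\end{proof}

\subsection{Group actions}
Throughout, $G$ is a finite group and $H$ is a subgroup of index at most two. A \emph{$G$-alphabet} is a finite set on which $G$ acts. The action extends to words by
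\[
g(a_1\cdots a_n)=\begin{cases} g(a_1)\cdots g(a_n)&\text{if } g\in H,\\ g(a_n)\cdots g(a_1)&\text{otherwise.}\end{cases}
\]
We call $g(w)$ a \emph{translate} of $w$. The setting of \cite{DE} is the case $G=H\times\Z/2\Z$, where the second factor is the involution.

Let $H_w=\{g\in H\mid g(w)=w\}$. Then $H_{xy}=H_x\cap H_y$. A congruence $\equiv$ on $\Sigma^*$ is \emph{stable} if it has finite index and $x\equiv y$ implies both $H_x=H_y$ and $g(x)\equiv g(y)$ for all $g\in G$.

Given finitely many regular languages, we can compute a stable congruence for which each of them is a union of classes. Indeed, let $\mu$ be a homomorphism to a finite monoid which recognizes them. Put $x\equiv y$ if $H_x=H_y$ and $\mu(g(x))=\mu(g(y))$ for all $g$.

\subsection{Attractors}
\begin{definition}
A set $\Gamma$ of positions of $w$ is an \emph{attractor} if every nonempty factor of $w$ has a translate of the form $w[i,j)$ with $i\leq p\leq j$ for some $p\in\Gamma$.
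\end{definition}
For trivial $G$ this is the notion of \cite{KP}, up to a factor of two in the size.

A word is \emph{$k$-simple} if it is a product of at most $k$ words, each of which has a period at most $k$. Such a word has an attractor of size at most $k^2$: take the first $k$ positions in each of the factors. An occurrence inside one factor can be shifted to the left by the period until it starts at one of these positions. Any other occurrence contains the initial position of a factor.

\subsection{Presburger arithmetic and EDT0L languages}
The subsets of $\N^d$ definable in Presburger arithmetic are effectively semilinear \cite{GS}. That is, they are finite unions of sets $e^{(0)}+\N e^{(1)}+\cdots+\N e^{(l)}$.

A language is \emph{EDT0L} if it has the form $\{h(\$)\mid h\in\mathcal R\}$, where $\$$ is a letter of an extended alphabet $C$ and $\mathcal R$ is a rational set of endomorphisms of $C^*$ \cite{Asv}. Such languages are effectively indexed \cite{Cul}. Hence their emptiness and finiteness problems are decidable \cite{Aho,Hay}.

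\section{Twisted word equations with forbidden factors}\label{sec:results}

\subsection{The initial setting}
Let $\Sigma$ be a $G$-alphabet. An \emph{expression} is a word whose symbols are letters of $\Sigma$ or twisted unknowns $g(X)$ with $g\in G$. An assignment $\sigma$ of words in $\Sigma^*$ to the unknowns extends to expressions by $\sigma(g(X))=g(\sigma(X))$.

\begin{definition}
A \emph{constraint} is a condition
\begin{equation}\label{eq:constraint}
T\in L_0P_1L_1\cdots P_\ell L_\ell\qquad(\ell\geq0),
\end{equation}
where the $L_i\subseteq\Sigma^*$ are regular languages, and the \emph{text} $T$ and the \emph{patterns} $P_i$ are expressions. It holds for $\sigma$ if $\sigma(T)\in L_0\sigma(P_1)L_1\cdots\sigma(P_\ell)L_\ell$.
\end{definition}

\begin{example}
The equation $U=V$ is the constraint $U\in\{1\}V\{1\}$, and regular constraints are the case $\ell=0$. The word $P$ is not a factor of $T$ if and only if $T\notin\Sigma^*P\Sigma^*$. A nonempty word $X$ is primitive if and only if $XX\notin\Sigma^+X\Sigma^+$.
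\end{example}

\subsection{The main results}
\begin{theorem}\label{thm:main}
There is an algorithm whose input is $G$, $H$, a $G$-alphabet $\Sigma$ and a Boolean combination $\Phi$ of constraints, and which decides whether the set of solutions of $\Phi$ is empty, finite or infinite. In particular, \textsc{NotContains} is decidable.
\end{theorem}

For the second result let $A$ be a $G$-alphabet and $\mu\colon A^*\to M$ a homomorphism to a finite monoid. We use first-order formulae whose variables range over the positions of a word $w\in A^*$. A \emph{term} has the form $x+c$, with a variable $x$ and $c\in\Z$. The atomic formulae are
\[
t_1\leq t_2,\qquad w[t_1,t_1+1)=a,\qquad \mu(w[t_1,t_2))=\eta,\qquad g(w[t_1,t_2))=w[t_3,t_4),
\]
where the $t_i$ are terms, $a\in A$, $\eta\in M$ and $g\in G$. An atomic formula is false if one of its terms is not a position or one of its factors is undefined. The \emph{width} of a formula is the largest $|c|$ in its terms, and its \emph{rank} is the nesting depth of its quantifiers.

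\begin{theorem}\label{thm:fo}
Given $G$, $H$, $A$, $\mu$, a sentence $\psi$ and a number $\gamma$, one can compute an EDT0L description of the set of all $w\in A^*$ which satisfy $\psi$ and have an attractor of size at most $\gamma$.
\end{theorem}

\section{Preparation}\label{sec:prep}

\subsection{Triangular systems}
A \emph{triangular system} $\cS$ is a conjunction of equations $X=f(Y)g(Z)$ and of negated constraints whose texts and patterns are single untwisted unknowns. Regular constraints count as negated constraints with $\ell=0$.

It is enough to prove Theorem~\ref{thm:main} for triangular systems. To see this, write $\Phi$ in disjunctive normal form. Replace each positive constraint (\ref{eq:constraint}) by an equation $T=Y_0P_1Y_1\cdots P_\ell Y_\ell$, with fresh unknowns $Y_i\in L_i$. Represent the letters and the empty word by unknowns with singleton regular constraints. Finally, introduce an unknown for each prefix of each expression.

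In each of the resulting systems the solutions restrict to solutions of $\Phi$, and every solution of $\Phi$ arises in this way. It has only finitely many extensions, since the values of the $Y_i$ are factors of $\sigma(T)$.

\subsection{Red positions and pieces}
Let $\cS$ be triangular, with unknowns $X_1,\ldots,X_p$ and $s$ equations. For a solution $\sigma$ put
\[
W(\sigma)=\sigma(X_1)\cdots\sigma(X_p).
\]
Each unknown occupies an interval of $W(\sigma)$. An equation $X=f(Y)g(Z)$ divides the interval of $X$ into two parts. The ends of the intervals of the unknowns and these dividing positions are the \emph{cuts}. There are at most $\zeta=p+s+1$ of them.

The equation also gives two isometries, from the intervals of $Y$ and $Z$ onto the two parts. They carry a factor to its translate by $f$ and by $g$, respectively. These maps and their inverses are the \emph{pairings}. The domain of a pairing is an interval whose ends are cuts.

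A position is \emph{red} if some sequence of pairings, possibly empty, takes it to a cut. The red positions divide $W(\sigma)$ into nonempty \emph{pieces}. Let $B$ be the set of all translates of the words which occur as pieces. We regard $B$ as a $G$-alphabet, and write $\widehat W\in B^*$ for the sequence of pieces. Let $\widehat\sigma(X)\in B^*$ be the part of $\widehat W$ which belongs to $X$. Pairings map pieces to pieces, so $\widehat\sigma$ solves the equations of $\cS$ over $B$.

\begin{lemma}\label{lem:pieces}
Every factor of $\widehat W$ of length at least two has a translate which occurs in $\widehat W$ with a cut in its interior. The alphabet $B$ has at most $2\zeta$ orbits.
\end{lemma}

\begin{proof}
The factor occupies an interval $I$ with a red position in its interior. Choose a sequence of pairings which takes this position to a cut. If the interior of $I$ contains no cut, then $I$ lies in the domain of the first pairing, and we replace $I$ by its image. Continuing, we reach an interval with a cut in its interior.

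Applied to factors of length two, this shows that each orbit has a representative next to a cut. The case $|\widehat W|\leq1$ is trivial.
\end{proof}

\section{Constraints in one unknown}\label{sec:one}

We are going to change the pieces, one orbit at a time. During such a change all other pieces are constants. It is therefore essential that the bound in the next proposition does not depend on the lengths of texts and patterns.

\begin{proposition}\label{prop:one}
Given $G$, $H$, $\Sigma$ and numbers $n,N$, one can compute a number $k$ with the following property. Let $\equiv$ be a stable congruence of index at most $N$. Let $\cC$ be a finite family of constraints in a single unknown $Z$, with at most $n$ patterns altogether, whose languages are unions of classes. Then for every $v\in\Sigma^*$ there is a $k$-simple word $v'\equiv v$ with $|v'|\geq|v|$ such that every constraint of $\cC$ which holds for $Z=v'$ also holds for $Z=v$.
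\end{proposition}

The proof takes up this section. We write $T(v)$ for the value of $T$ at $Z=v$.

\subsection{Fixing the parameters}
Put $m=2n|G|$. Choose $\nu\geq1$ so large that $\Lambda=2N\nu$ satisfies
\begin{equation}\label{eq:nu}
2^\nu>|G|\,\Lambda\,\bigl(2m(2\Lambda+N)+2\bigr),
\end{equation}
and let $Q=(m+1)(\Lambda+N)$.

We use induction on $n$. Suppose that some pattern $P_i$ is a constant word of length less than $3Q$. Replace $L_{i-1}P_iL_i$ by a single regular language, and refine $\equiv$ to a stable congruence for which this language is a union of classes. There are only finitely many possibilities for $\equiv$, $L_{i-1}$, $P_i$ and $L_i$. So the new index has a computable bound, and induction applies.

From now on every constant pattern has length at least $3Q$. We show that $v'$ can be chosen $6Q$-simple in this case, which includes $n=0$.

Let $\cP$ consist of the longest constant prefix and the longest constant suffix of each pattern, together with all their translates. Then $|\cP|\leq m$, and $\cP$ contains the constant patterns.

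\subsection{The prefix and the suffix}
Consider the factors of $v$ of length $2Q$ which have no period at most $Q$. If there are none, then $v$ is $6Q$-simple by Lemma~\ref{lem:windows}, and we take $v'=v$. Otherwise let $x=v[a,a+2Q)$ be the first of them and $v[b-2Q,b)$ the last. By the same lemma, $v[0,a)$ and $v[b,|v|)$ have periods at most $Q$. If $b-a\leq6Q$, then $v$ is again $6Q$-simple. So assume $b-a>6Q$.

Call a number $j$ \emph{dangerous} if some word of $\cP$ has a suffix of length $j-a$ which begins with $x$. Two occurrences of $x$ in a word are more than $Q$ apart. Hence each word of $\cP$ accounts for at most one dangerous number in $(a+2Q,a+3Q]$. By the choice of $Q$, there is an $e$ such that
\begin{equation}\label{eq:safe}
(e,\,e+\Lambda+N]\subseteq(a+2Q,\,a+3Q]\quad\text{contains no dangerous number.}
\end{equation}
Let $\alpha=v[0,e)$. The mirror image of this construction gives a suffix $\beta$ of $v$. They do not overlap, so $v=\alpha c\beta$. Each of $\alpha$ and $\beta$ is a product of two words with periods at most $3Q$.

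\subsection{The new core}
Consider the graph whose vertices are the classes of $\equiv$, with an edge labelled $d$ from $[y]$ to $[yd]$ for each $d\in\Sigma$. The word $c$ labels a path starting at $[1]$.

Suppose that each strongly connected component visited by this path is a simple cycle or a vertex without a loop. Then $c$ is a product of at most $2N$ words with periods at most $N$. So $v$ is $6Q$-simple and we are done.

Otherwise some vertex of a visited component has two outgoing edges inside that component. At this vertex there are closed paths of length at most $N$ whose labels $s,t$ begin with different letters. Thus there are words $y_1,y_2$ of length less than $N$ such that
\[
y_1\,y\,y_2\equiv c\qquad\text{for all } y\in\{s,t\}^*.
\]
The set $\{st,ts\}^\nu$ consists of $2^\nu$ words of a common length $\lambda\leq\Lambda$.

Call two words \emph{related} if one is conjugate to a translate of the other. This is an equivalence relation, and a word of length $\lambda$ has at most $|G|\Lambda$ relatives. Call a word of length $\lambda$ \emph{exposed} if it occurs within the first or the last $2\Lambda+N$ letters of a word of $\cP$. There are at most $2m(2\Lambda+N)$ exposed words. By (\ref{eq:nu}) we can choose $u_1,u_2,u_3\in\{st,ts\}^\nu$ which are pairwise unrelated and not related to any exposed word.

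Let $C$ be the sum of $2|v|+2N$ and the greatest length of a text or pattern. Put $R=3C+3$ and
\[
c'=y_1\,u_1^R\,u_2^R\,u_3^R\,y_2,\qquad v'=\alpha c'\beta .
\]
Then $c'\equiv c$, so $v'\equiv v$. The word $v'$ is $6Q$-simple and longer than $v$. Moreover, $c'$ is longer than every constant factor of a text or pattern.

For an expression $T$, each symbol $f(Z)$ contributes a \emph{copy} $f(v')$ to $T(v')$. The occurrence of $f(c')$ in it is its \emph{core}, and the three occurrences of $f(u_i^R)$ are its \emph{runs}.

\subsection{Occurrences in the new words}
\begin{lemma}\label{lem:ends}
Suppose that $v'[i,j)$ is a suffix of a word $p\in\cP$, and that $i=0$ or $j-i\geq3Q$. Then $j\notin(e,e+|c'|]$. The mirror statement holds for prefixes of words of $\cP$.
\end{lemma}

\begin{proof}
Suppose that $e<j\leq e+\Lambda+N$. Then $j\leq a+3Q$, so $i\leq a$. Hence $v'[a,j)$ is a suffix of $p$ which begins with $x$. So $j$ is dangerous, contrary to (\ref{eq:safe}).

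Suppose that $e+\Lambda+N<j\leq e+|c'|$. Then $j-i\geq2Q\geq2\Lambda+N$, and $j$ lies at least $\lambda$ letters beyond the start of the first run. Therefore the $2\Lambda+N$ letters before $j$ include $\lambda$ consecutive letters of a single run. These form an exposed conjugate of $u_1$, $u_2$ or $u_3$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:align}
Let $T$ be a text of $\cC$ and $g\in G$. Every occurrence of $g(v')$ in $T(v')$ coincides with a copy $f(v')$. Moreover, $f^{-1}g\in H$ and $f(v)=g(v)$.
\end{lemma}

\begin{proof}
Each maximal stretch of $T(v')$ outside the runs has length at most $C$. The middle run of the given occurrence has length $R\lambda>2\lambda+3C$. It therefore shares at least $\lambda$ letters with a run of some copy $f(v')$. As the $u_i$ are unrelated, this is the middle run of that copy.

Let $J$ be the maximal interval of period $\lambda$ which contains both middle runs. In the occurrence and in the copy, $J$ extends fewer than $\lambda$ letters to the left of the middle run, again because the $u_i$ are unrelated. Thus the two middle runs start less than $\lambda$ apart. The runs to their left then share at least $\lambda$ letters, so they come from the same $u_i$. This means that $f$ and $g$ lie in the same coset of $H$.

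Consequently $g(v')$ arises from $f(v')$ by a permutation of the alphabet. So $J$ starts at the same distance from the beginning of both, and the occurrence coincides with the copy. Finally, $f^{-1}g\in H_{v'}=H_v$.
\end{proof}

\begin{lemma}\label{lem:cores}
Let $T$ be a text and $P$ a pattern of $\cC$, and consider an occurrence of $P(v')$ in $T(v')$. Every core of $T(v')$ which meets this occurrence is one of the cores of $P(v')$.
\end{lemma}

\begin{proof}
First let $P$ be constant, and suppose that the occurrence meets the core of a copy $f(v')$. It is too short to contain the core, so its first or last letter lies in the core. Apply $f^{-1}$, recalling that $\cP$ is closed under $G$. By symmetry we may assume that the copy is $v'$ and that the last letter lies in $c'$. The part of the occurrence inside the copy is either a prefix of $v'$, or the whole pattern, which has length at least $3Q$. Both cases contradict Lemma~\ref{lem:ends}.

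Now let $P=p_0\,g_1(Z)\,p_1\cdots g_r(Z)\,p_r$ with $r\geq1$ and constant words $p_i$. By Lemma~\ref{lem:align}, each $g_i(v')$ coincides with a copy in $T(v')$, and their cores coincide. For $0<i<r$, any copy which met $p_i$ would be contained in $p_i$, and $p_i$ is too short for that.

Suppose that $p_0$ meets the core of a copy. This copy lies to the left of $g_1(v')$. Hence a prefix of $p_0$ is a suffix of the copy and starts in its core. After applying the inverse twist, this contradicts Lemma~\ref{lem:ends} or its mirror statement. The argument for $p_r$ is symmetric.
\end{proof}

\subsection{The end of the proof}
Suppose that a constraint of $\cC$ holds for $v'$, say
\[
T(v')=x_0\,P_1(v')\,x_1\cdots P_\ell(v')\,x_\ell\qquad\text{with } x_i\in L_i .
\]
All words $P_i(v')$ are nonempty. By Lemma~\ref{lem:cores}, each core of $T(v')$ lies inside one $x_i$ or is a core of one $P_i(v')$.

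Replace every core $f(c')$ by $f(c)$. This turns $T(v')$ into $T(v)$. By the last assertion of Lemma~\ref{lem:align}, it turns $P_i(v')$ into $P_i(v)$. Since $f(c')\equiv f(c)$, it turns each $x_i$ into a congruent word, which still belongs to $L_i$. So the constraint holds for $v$, and Proposition~\ref{prop:one} is proved.\qed

\section{Solutions with small attractors}\label{sec:small}

\begin{proposition}\label{prop:small}
Given a triangular system $\cS$, one can compute a number $\gamma$ such that for every solution $\sigma$ there is a solution $\sigma'$ for which $|W(\sigma')|\geq|W(\sigma)|$ and $W(\sigma')$ has an attractor of size at most $\gamma$.
\end{proposition}

\begin{proof}
Compute a stable congruence for the languages of $\cS$, of index $N$. Let $n$ be the total number of patterns, and let $k$ be given by Proposition~\ref{prop:one}.

We use the notation of Section~\ref{sec:prep}. For every $G$-equivariant map $\tau\colon B\to\Sigma^+$, the assignment $\tau\widehat\sigma$ solves the equations of $\cS$. We start with the inclusion $\tau(b)=b$, for which $\tau\widehat\sigma=\sigma$. We modify $\tau$ on one orbit after another, keeping the invariant that $\tau\widehat\sigma$ solves $\cS$.

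Let $b$ represent the next orbit, and let $S$ be its stabilizer in $G$. We define a word $v$ and an expression $E$ in the unknown $Z$ with $E(v)=b$.
\begin{itemize}
\item If $S\subseteq H$, put $v=b$ and $E=Z$.
\item Otherwise choose $r\in S\setminus H$. Then $b=v\,d\,r(v)$ with $|d|\leq1$ and $r(d)=d$. Put $E=Z\,d\,r(Z)$.
\end{itemize}
For each negated constraint of $\cS$, take the values of its text and patterns under $\widehat\sigma$. For each letter in the orbit of $b$, choose a way to write it as $g(b)$ and substitute $g(E)$ for it. For all other letters substitute their current values under $\tau$. We obtain a family $\cC$ of constraints in $Z$, none of which holds for $v$.

Proposition~\ref{prop:one} gives a word $v'$ for which none of them holds either. The word $E(v')$ is fixed by $S$. Indeed, $S\cap H$ fixes each letter of $b$, and it fixes $v'$ because $H_{v'}=H_v$. In the second case we use in addition that $r$ normalizes $S\cap H$ and that $r^2\in S\cap H$. We may therefore redefine $\tau(g(b))=g(E(v'))$ for all $g\in G$. This keeps the invariant and shortens no value of $\tau$.

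At the end, put $\sigma'=\tau\widehat\sigma$. Every $\tau(b)$ is $(2k+1)$-simple, and $W(\sigma')=\tau(\widehat W)$. Let $\Gamma$ consist of the images of the cuts together with, for each orbit of $B$, an attractor of size at most $(2k+1)^2$ inside the image of one piece from this orbit.

A factor inside the image of a single piece has a translate which touches $\Gamma$. Any other occurrence meets the images of at least two consecutive pieces and contains all boundaries between these images. By Lemma~\ref{lem:pieces}, it has a translate which contains the image of a cut. So $\Gamma$ is an attractor, of size at most $\gamma=\zeta+2\zeta(2k+1)^2$.
\end{proof}

\section{Part 2: Compression and $\delta$-periodic words}\label{sec:compress}

We turn to Theorem~\ref{thm:fo}. Put $\delta=2|G|$.

\subsection{Keys and breaks}
For each $G$-alphabet $A$, fix a numbering of the $G$-orbits of those words in $A^{2\delta}$ which have no period at most $\delta$.

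Let $w\in A^*$ have length $n$. The \emph{window} at a position $p$ with $\delta\leq p\leq n-\delta$ is $w[p-\delta,p+\delta)$. If it has no period at most $\delta$, then the \emph{key} of $p$ is the number of its orbit. All other positions have key $\infty$.

The \emph{breaks} of $w$ are $0$, $n$, and all positions whose key is finite and not larger than the key of either neighbour. They divide $w$ into \emph{blocks}. Number the breaks from left to right, starting with $0$. The \emph{index} $\ind(p)$ of a position $p$ is the number of the last break which is at most $p$.

\begin{lemma}\label{lem:breaks}
Let $|A|\leq K$, and put $D=2K^{2\delta}+3\delta$.
\begin{enumerate}
\item If $n\geq2$, then there are fewer than $n$ blocks.
\item For all positions $p,p'$ we have $|\ind(p)-\ind(p')|\leq\frac23|p-p'|+2$.
\item Every block has the form $xu^ez$ with $u\neq1$, $e\geq0$ and $|xuz|\leq D$.
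\item Suppose $g(w[i,j))=w[i',j')$, and let $\iota$ be the corresponding isometry between the intervals. A position $p$ with $i+\delta<p<j-\delta$ is a break if and only if $\iota(p)$ is a break.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n\geq2$, then $1$ and $n-1$ are not breaks, since $\delta\geq2$. This gives (1).

For (2) we show that no three consecutive positions are breaks. Otherwise all three have the same finite key, so their windows are translates of each other. As $H$ has index at most two, some $h\in H$ maps one of these windows to another one, at an offset $d\in\{1,2\}$ to its right. In the union of these two windows, moving $d$ letters to the right applies $h$. The union therefore has period $d\cdot\operatorname{ord}(h)\leq\delta$. It contains the middle window, a contradiction.

It follows that $l$ consecutive blocks have total length at least $(3l-1)/2$. If the indices of $p$ and $p'$ differ by $l+1$, then $l$ whole blocks lie between them. This gives (2).

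For (3) let $\kappa=K^{2\delta}$. A position with finite key which is not a break has a neighbour with a smaller key. So every position with finite key is at distance less than $\kappa$ from a break. Let $w[s,t)$ be a block of length at least $2\kappa+2\delta$. Then all factors of length $2\delta$ of $w[s+\kappa,t-\kappa)$ have a period at most $\delta$. By Lemma~\ref{lem:windows}, so does this word, and the block has the required form. For shorter blocks take $e=0$.

Finally, (4) holds because the windows at $p-1$, $p$ and $p+1$ lie in $w[i,j)$, and $\iota$ maps them to translates.
\end{proof}

\begin{definition}
Let $A'$ be a $G$-alphabet and let $\varphi\colon A'\to A^+$ be injective and $G$-equivariant. A word $w'=a_1\cdots a_l$ over $A'$ is a \emph{compression} of $w$ via $\varphi$ if $\varphi(a_1),\ldots,\varphi(a_l)$ is the sequence of blocks of $w$.
\end{definition}

Every word has a compression: let $A'$ consist of the translates of its blocks. The positions of $w'$ are the indices of the breaks of $w$.

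\subsection{The size of the alphabet}
Fix $\gamma$ and put $r=2\delta+8$. We call $w$ \emph{anchored} if there is a set $\Gamma$ of at most $\gamma+2$ positions, including $0$ and $|w|$, such that every nonempty factor has a translate $w[i,j)$ with $i-r\leq p\leq j+r$ for some $p\in\Gamma$.

A word with an attractor of size at most $\gamma$ is anchored. The letters of an anchored word belong to at most $(2r+2)(\gamma+2)$ orbits.

\begin{lemma}\label{lem:anchored}
A compression $w'$ of an anchored word $w$ is anchored.
\end{lemma}

\begin{proof}
We use the set $\ind(\Gamma)$. Let $s<t$ be breaks of $w$ with indices $S,T$. If $s\leq\delta$ or $t\geq|w|-\delta$, then $w'[S,T)$ is within distance $\delta$ of an end of $w'$.

Otherwise a translate of $w[s-\delta-1,t+\delta+1)$ occurs within distance $r$ of some $p\in\Gamma$. By Lemma~\ref{lem:breaks}(4), the breaks from $s$ to $t$ correspond to consecutive breaks in that occurrence. They delimit a translate $w'[S',T')$ of $w'[S,T)$. The position $p$ is within distance $r+\delta+1$ of the interval between the breaks numbered $S'$ and $T'$. By Lemma~\ref{lem:breaks}(2), the distance from $\ind(p)$ to $[S',T']$ is at most $\frac23(r+\delta+1)+2=r$.
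\end{proof}

\section{The finite automaton $\cA$}\label{sec:automaton}

Let $A_0$, $\mu_0\colon A_0^*\to M$, $\psi$ and $\gamma$ be the input of Theorem~\ref{thm:fo}. Having an attractor of size at most $\gamma$ is a first-order property: there exist $p_1,\ldots,p_\gamma$ such that for all $i<j$ there are $i',j'$ and $g$ with $g(w[i,j))=w[i',j')$ and $i'\leq p_l\leq j'$ for some $l$. Let $\psi_0$ be the conjunction of $\psi$ with this sentence.

Choose $q\geq1$ and $\rho\geq6\delta+18$ such that $\psi_0$ has rank at most $q$ and width at most $\rho$. Put
\[
K=\max\bigl\{|A_0|,\ |G|(2r+2)(\gamma+2)\bigr\},
\]
and let $D$ be as in Lemma~\ref{lem:breaks}. From now on all $G$-alphabets are subsets of $\{1,\ldots,K\}$.

\subsection{States}
A \emph{state} is a triple $(A,\mu,\chi)$, where $A$ is a $G$-alphabet, $\mu\colon A^*\to M$ is a homomorphism, and $\chi$ is a sentence of rank at most $q$ and width at most $\rho$. We keep sentences in the usual normal form, with a fixed variable for each depth and Boolean combinations written without repetitions. Then there are finitely many states, and we can list them. A \emph{model} of the state is a word in $A^*$ which satisfies $\chi$. The \emph{initial state} is $(A_0,\mu_0,\psi_0)$.

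\subsection{Schemes}
A \emph{scheme} from $(A,\mu)$ to $(A',\mu')$ assigns to each $a\in A'$ words $x_a,u_a,z_a\in A^*$ with $u_a\neq1$ and $|x_au_az_a|\leq D$. There are finitely many schemes. For $e\in\N^{A'}$ put
\[
\varphi_e(a)=x_a\,u_a^{e_a}\,z_a .
\]
For fixed words $y,y'$ over $A'$, the following conditions on $e$ and on numbers $i,j,i',j'$ are effectively definable in Presburger arithmetic:
\begin{equation}\label{eq:pres}
\varphi_e(y)[i,i+1)=b,\qquad g(\varphi_e(y)[i,j))=\varphi_e(y')[i',j'),\qquad \mu(\varphi_e(y)[i,j))=\eta .
\end{equation}
The first is a Boolean combination of linear inequalities and congruences with fixed moduli. The second reduces to the first by quantifying over the letters. For the third, note that the factor is a product of boundedly many fixed words and powers of fixed words, with definable exponents, and that $\mu(u^l)$ is ultimately periodic in $l$.

We call $e$ \emph{admissible} if $\varphi_e$ is an injective equivariant map $A'\to A^+$ and $\mu\varphi_e=\mu'$. By (\ref{eq:pres}), this is a Presburger condition.

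\subsection{Transitions}
The next lemma replaces the rewriting of an equation in the usual recompression. Its point is that neither the rank nor the width increases.

\begin{lemma}\label{lem:translate}
Given a state $(A,\mu,\chi)$ and a scheme from $(A,\mu)$ to $(A',\mu')$, one can compute finitely many states $(A',\mu',\chi_l)$ and Presburger formulae $\pi_l(e)$ such that the following are equivalent for all admissible $e$ and all words $w'$ over $A'$.
\begin{enumerate}
\item The word $w'$ is a compression of $w=\varphi_e(w')$ via $\varphi_e$, and $w$ satisfies $\chi$.
\item For some $l$, the formula $\pi_l(e)$ holds and $w'$ satisfies $\chi_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{mixed formula} has two sorts of variables, for positions of $w'$ and for natural numbers. It is built from Presburger formulae and from atomic formulae about $w'$ of width at most $\rho$, by Boolean operations and quantifiers of both sorts. Its rank counts only the quantifiers over positions.

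Every mixed formula is effectively equivalent to a finite disjunction of formulae $\pi\wedge\chi'$, where $\pi$ is a Presburger formula and $\chi'$ is a formula about $w'$ of no larger rank. Indeed, such disjunctions are closed under Boolean operations. An existential quantifier distributes over the disjunction, and then binds in only one of the two conjuncts. It therefore suffices to express (1) by a mixed formula of rank at most $q$.

\smallskip\noindent\emph{Coding positions.}
We code a position $x$ of $w$ by a pair $(X,o)$ with $x=|\varphi_e(w'[0,X))|+o$. Here $o$ is less than the length of the image of the letter following $X$, and $o=0$ if $X=|w'|$.

The \emph{neighbourhood} of $X$ consists of the $\rho$ letters before and the $\rho$ letters after $X$, or fewer if $w'$ ends. There are finitely many possible neighbourhoods, and each is described by a quantifier-free formula of width at most $\rho$. We may therefore always distinguish cases according to the neighbourhoods of the variables. Once these are fixed, (\ref{eq:pres}) applies to their images under $\varphi_e$.

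The word $w'$ is a compression of $w$ if and only if, for each code $(X,o)$, the coded position is a break exactly when $o=0$. Being a break depends only on the $\delta+1$ letters on either side, or on as many as exist. These lie in the image of the neighbourhood of $X$. So this condition is a mixed formula of rank one. We assume it from now on. In particular, $X=\ind(x)$.

In $\chi$ we replace each quantifier over $x$ by quantifiers over its code $(X,o)$. It remains to translate the atomic formulae without quantifying over positions.

\smallskip\noindent\emph{Terms.}
Let $|c|\leq\rho$. By Lemma~\ref{lem:breaks}(2), the neighbourhood of $X$, together with a Presburger condition on $o$ and $e$, tells us whether $x+c$ is a position. If it is, its code is $(X+c',o')$ with
\begin{equation}\label{eq:shift}
|c'|\leq\tfrac23\rho+2\leq\rho-2\delta-4 .
\end{equation}
We distinguish cases according to $c'$, and define $o'$ by a Presburger formula. By (\ref{eq:shift}), a further shift by at most $2\delta+4$ stays within width $\rho$.

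\smallskip\noindent\emph{Order, letters and values in $M$.}
The order of positions is the lexicographic order of their codes. Letters are given by (\ref{eq:pres}). For $\mu(w[i,j))$ we use (\ref{eq:pres}) if $\ind(i)=\ind(j)$. Otherwise this value is the product of three elements: the value of a suffix of a block, $\mu'(w'[\ind(i)+1,\ind(j)))$, and the value of a prefix of a block. We take the disjunction over all suitable triples.

\smallskip\noindent\emph{Equality of factors.}
Call the interval from $i$ to $j$ \emph{long} if there is a break $p$ with $i+\delta<p<j-\delta$, and \emph{short} otherwise. For a short interval we have $\ind(j)-\ind(i)\leq2\delta+1$. Hence it lies in the image of one neighbourhood.

For a long interval let $s$ and $t$ be the first and the last such break, with indices $S$ and $T$. Its \emph{head} is $w[i,s)$, its \emph{body} is $w'[S,T)$, and its \emph{tail} is $w[t,j)$. We have
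\[
\ind(i)<S\leq\ind(i)+\delta+1,\qquad \ind(j)-\delta-1\leq T\leq\ind(j).
\]
The first break after $i+\delta$ and the last break before $j-\delta$, if they exist, are determined by the neighbourhoods and Presburger conditions. The interval is long exactly if both exist and their indices satisfy $S\leq T$. So all these cases can be distinguished by mixed formulae of rank zero.

By Lemma~\ref{lem:breaks}(4) and the injectivity and equivariance of $\varphi_e$, we have $g(w[i,j))=w[i',j')$ if and only if one of the following holds.
\begin{itemize}
\item Both intervals are short, and $g$ maps the first word to the second.
\item Both are long, and $g$ maps the head, body and tail of the first to those of the second. For $g\notin H$, head and tail are exchanged.
\end{itemize}
The conditions on short intervals, heads and tails are instances of (\ref{eq:pres}). The condition on the bodies is an atomic formula about $w'$. By (\ref{eq:shift}), its width is at most $\rho$.
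\end{proof}

For each state, each scheme and each $l$ as in the lemma, the automaton $\cA$ has a \emph{transition} from $(A,\mu,\chi)$ to $(A',\mu',\chi_l)$. Its label is the set of all $\varphi_e$ for which $e$ is admissible and $\pi_l(e)$ holds.

\subsection{Soundness and completeness}
\begin{proposition}\label{prop:paths}
The models of the initial state are exactly the words $\varphi_1\cdots\varphi_t(y)$, where $\varphi_1,\ldots,\varphi_t$ belong to the labels along a path in $\cA$ from the initial state, $t\geq0$, and $y$ is a model of the last state with $|y|\leq1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:translate}, each map in the label of a transition takes models of its target to models of its source. So all these words are models.

For the converse we show that every anchored model $w$ of any state $(A,\mu,\chi)$ is obtained from a path starting at that state. This suffices, because the models of $\psi_0$ are anchored.

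We use induction on $|w|$, the case $|w|\leq1$ being clear. Otherwise let $w'$ be the compression of $w$ over the set $A'$ of translates of its blocks. It is shorter than $w$, and it is anchored by Lemma~\ref{lem:anchored}. Hence $|A'|\leq K$, and we may name the letters of $A'$ by numbers in $\{1,\ldots,K\}$.

By Lemma~\ref{lem:breaks}(3), the map $\varphi$ from letters to the words they stand for equals $\varphi_e$ for some scheme and some $e$. This $e$ is admissible for $\mu'=\mu\varphi$. Lemma~\ref{lem:translate} gives a transition whose label contains $\varphi$ and whose target has the model $w'$. Now apply the induction hypothesis to $w'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fo}]
The automaton $\cA$ is finite and computable, and we can test which words of length at most one are models of a state. By Proposition~\ref{prop:paths}, it remains to realize each label by a rational set of endomorphisms.

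The set of vectors $e$ in a label is effectively semilinear. Consider one of its linear parts $e^{(0)}+\sum_l\N e^{(l)}$, and introduce a new letter $\hat a$ for each $a\in A'$. We apply the following substitutions, each to all $a$ simultaneously:
\begin{itemize}
\item first $a\mapsto x_a\hat az_a$;
\item then any sequence of the substitutions $\hat a\mapsto u_a^{e^{(l)}_a}\hat a$;
\item finally $\hat a\mapsto u_a^{e^{(0)}_a}$.
\end{itemize}
On words over $A'$ this produces exactly the required maps $\varphi_e$. The word $y$ is produced from the start symbol by one more endomorphism.
\end{proof}

\section{Putting it all together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:prep} we may assume that the input is a triangular system $\cS$. Let $\mu$ recognize all its regular languages.

There is a sentence $\psi$ whose models are exactly the words $W(\sigma)$ for the solutions $\sigma$ of $\cS$. It begins by quantifying existentially over the cuts. Each equation then becomes a conjunction of two equalities of factors. A negated constraint says that the interval of the text contains no positions $i_1\leq j_1\leq\cdots\leq i_\ell\leq j_\ell$ such that each $w[i_l,j_l)$ equals the factor of the $l$th pattern and the remaining factors lie in $L_0,\ldots,L_\ell$.

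Compute $\gamma$ by Proposition~\ref{prop:small}. By Theorem~\ref{thm:fo}, the models of $\psi$ with an attractor of size at most $\gamma$ form an effective EDT0L language $L$. By Proposition~\ref{prop:small}, $\cS$ has a solution if and only if $L\neq\emptyset$.

Further, $\cS$ has infinitely many solutions if and only if the lengths $|W(\sigma)|$ are unbounded. By the length assertion in Proposition~\ref{prop:small}, this happens if and only if $L$ is infinite. Both properties of $L$ are decidable.
\end{proof}

\section{String functions, free groups and Kleene stars}\label{sec:cons}

\subsection{Replacing the first occurrence}
Let $\operatorname{replace}(T,P,U)$ be the word obtained from $T$ by replacing the leftmost occurrence of $P$ by $U$. If $P$ does not occur, its value is $T$.

\begin{corollary}
The existential theory of $\Sigma^*$ with concatenation, regular constraints, the factor relation, primitivity and the function $\operatorname{replace}$ is decidable.
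\end{corollary}

\begin{proof}
After naming subterms by new unknowns, it suffices to define the graph of $\operatorname{replace}$ existentially. If $P=1$, the value is $UT$. If $T\notin\Sigma^*P\Sigma^*$, it is $T$. Otherwise it is $XUY$, where $T=XPY$, $P=P'a$ for some letter $a$, and $XP'\notin\Sigma^*P\Sigma^*$.
\end{proof}

\subsection{Free groups}
\begin{corollary}
Let $F$ be a finitely generated free group, whose elements are written as reduced words. Satisfiability is decidable for Boolean combinations of equations over $F$ and of constraints (\ref{eq:constraint}) on the reduced words of the unknowns.
\end{corollary}

\begin{proof}
Take $G=\Z/2\Z$ and $H=1$, with $G$ acting by inversion $w\mapsto\overline w$. Being reduced is a regular constraint. With new unknowns, equations and inequations over $F$ reduce to equations $XY=Z$ over $F$ and regular constraints. For reduced words, $XY=Z$ holds in $F$ if and only if there are words $P,Q,R$ with $X=PQ$, $Y=\overline QR$ and $Z=PR$. Now apply Theorem~\ref{thm:main}.
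\end{proof}

\subsection{Unknowns under a star}
Distributing over unions, Theorem~\ref{thm:main} covers membership and non-membership for all regular expressions in which unknowns occur outside of stars. This restriction cannot be dropped.

\begin{proposition}
Satisfiability of Boolean combinations of word equations and conditions $T\in P_1^*P_2^*$ is undecidable, even over one letter.
\end{proposition}

\begin{proof}
Identify words with their lengths. We can express addition, divisibility, and the condition $d\notin n\N+n'\N$. For $n\geq2$, the largest number outside $n\N+(n+1)\N$ is $n(n+1)-2n-1$, by Sylvester's formula. So $z=n(n+1)$ holds if and only if both $n$ and $n+1$ divide $z$, and $z=d+2n+1$ for some natural number $d\notin n\N+(n+1)\N$. The cases $n=0,1$ are treated separately.

The identity $(x+y)(x+y+1)=x(x+1)+y(y+1)+2xy$ now defines multiplication. The claim follows from the undecidability of Hilbert's tenth problem \cite{Mat}.
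\end{proof}

We leave open whether the problem is decidable when unknowns under a star occur only in constraints which are not negated.

\end{document}
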